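\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\ot}{\otimes}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Deformations of separable $C^*$-algebras]{Hochschild cohomology and deformations of separable $C^*$-algebras}
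\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L05, 46M20; 46H25, 22D25, 43A65}
\keywords{Hochschild cohomology, Perturbations of $C^*$-algebras, Kadison--Kastler problem, Uniformly bounded representations.}

\begin{abstract}
The bounded Hochschild cohomology of a von Neumann algebra with coefficients in itself vanishes in positive degrees. As a consequence, the product of a von Neumann algebra has no non-trivial small deformations.

We show that both statements fail for separable $C^*$-algebras. There is a separable exact $C^*$-algebra $A$ such that $H^n(A,A)$ is infinite dimensional for every $n \geq 2$. In degree two, a cocycle of this kind is integrated to a norm analytic path of products which are pairwise non-isomorphic. In particular, separable $C^*$-algebras can be arbitrarily close in the sense of Kadison and Kastler without being isomorphic.

The examples are split extensions built from the complementary series of a group acting on a tree. They are told apart by the best exponent in an interpolation inequality.
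\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of B. E. Johnson and of I. Raeburn and J. L. Taylor says that a Banach algebra $A$ is stable as soon as the bounded Hochschild cohomology groups $H^2(A,A)$ and $H^3(A,A)$ vanish. Stability implies that every associative product on $A$ which is close enough in norm to the given one defines an algebra isomorphic to $A$. See \cite{Joh:PBA}, \cite{RaTa:HCP}.

This paper is concerned with the following two questions:
\vspace{5pt}

\emph{Does $H^n(A,A)$ vanish for $n \geq 2$ when $A$ is a separable $C^*$-algebra? And can a small perturbation change the isomorphism class of such an algebra?}
\vspace{5pt}

Degree one is left out because separable $C^*$-algebras often have outer derivations. For von Neumann algebras the first question is the problem of R. V. Kadison and J. R. Ringrose, see \cite{KaRi:COA}, \cite{SiSm:HCN}. A recent preprint of OpenAI answers it positively in all degrees, \cite{Ope:VHB}. It follows that a cocycle on a $C^*$-algebra $A$ has a primitive with values in $A^{**}$, and the issue is whether one can be found with values in $A$. We know of no separable $C^*$-algebra in the literature for which this fails in a degree $n \geq 2$.

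The second question has an older spatial form. Kadison and D. Kastler measured the distance between two algebras of operators on the same Hilbert space by the Hausdorff distance between their unit balls. They conjectured that sufficiently close algebras are isomorphic, and even unitarily conjugate, \cite{KaKa:PNA}. M.-D. Choi and E. Christensen found counterexamples among \emph{non-separable} $C^*$-algebras, \cite{ChCh:COI}. Johnson showed that in the separable case a conjugating unitary cannot always be chosen near the identity, \cite{Joh:CPT}. On the positive side, Christensen, A. Sinclair, R. Smith, S. White, and W. Winter proved the conjecture for separable \emph{nuclear} $C^*$-algebras, \cite{CSSWW:PNC}. We also recall a 2026 announcement by OpenAI of close separable $C^*$-algebras which are not unitarily conjugate. We have not been able to consult that work, and we do not use it. The question considered here is the one about abstract isomorphism.

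A natural place to look for examples is among split extensions. Let $J$ and $B$ be $C^*$-algebras, and let $\iota$ and $\iota'$ be $*$-homomorphisms from $B$ to the multiplier algebra $M(J)$ which are injective modulo $J$. If $\|\iota - \iota'\|$ is small, then $J + \iota(B)$ and $J + \iota'(B)$ are close. Voiculescu's theorem prevents this from giving a separable example when $J$ consists of the compact operators. For other ideals one is led to ask:
\vspace{5pt}

\emph{Can two $*$-homomorphisms $B \to M(J)$ be conjugate by a Hilbert space unitary near the identity, and still be in different positions relative to the commutant of $J$?}
\vspace{5pt}

They can. Let $G$ be a free product of three groups of order two. The construction of T. Pytlik and R. Szwarc, \cite{PySz:AFU}, provides inequivalent unitary representations $\sigma_r$ of $G$ such that $r \mapsto \sigma_r(g)$ is analytic \emph{uniformly} in $g \in G$. The regular representation $\lambda$ absorbs each $\sigma_r$, and the uniformity makes the absorbing unitary analytic in operator norm. The homomorphisms $\lambda_g \mapsto \lambda_g \ot \sigma_r(g)$ of $C^*_r(G)$ therefore form an analytic path in the completely bounded norm. The absorbing unitary does not commute with the right regular representation, and this allows the parameter $r$ to be recovered.

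Our first main result answers the question on cohomology.

\begin{thm}\label{t:coh}
There is a separable unital exact $C^*$-algebra $A$ such that $H^n(A,A)$ has dimension at least $2^{\aleph_0}$ for every $n \geq 2$. The same holds for the completely bounded Hochschild cohomology.
\end{thm}

The second one shows that a class of degree two can be tangent to a genuine deformation. Put $I := (1/\sqrt{2},1)$.

\begin{thm}\label{t:def}
There are separable unital exact $C^*$-algebras $A_r$, $r \in I$, acting on one separable Hilbert space and each having exactly one non-trivial closed ideal, such that:
\begin{enumerate}
\item For $r \neq t$, the complex algebras $A_r$ and $A_t$ are not isomorphic.
\item For $r,t \in I$ there is a unital $*$-preserving linear bijection $\Theta_{t,r} : A_r \to A_t$ with
\[
\|\Theta_{t,r} - \id\|_{\cb} \leq \frac{72 \, |r-t|}{(1 - \max\{r,t\})^{3}}.
\]
\item For fixed $r$, the products $m_t(a,a') := \Theta_{t,r}^{-1}\big(\Theta_{t,r}(a)\Theta_{t,r}(a')\big)$ on $A_r$ depend real analytically on $t$ in the norm of bilinear maps. The derivative at $t = r$ represents a non-zero class in $H^2(A_r,A_r)$.
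\end{enumerate}
In particular, $A_r$ is not stable, and the Kadison--Kastler distance between the non-isomorphic algebras $A_r$ and $A_t$ tends to zero as $t \to r$.
\end{thm}

Thus nuclearity cannot be weakened to exactness in \cite{CSSWW:PNC}, even if only an abstract isomorphism is asked for. Our algebras are neither nuclear nor simple, and we make no claim about the cohomology of algebras in those two classes.

Several ingredients have a history. The use of extensions as a source of close algebras goes back to \cite{ChCh:COI}. Uniformly close but inequivalent representations of free groups are studied in \cite{BOT:US}. G. Pisier showed that for non-nuclear algebras a similarity cannot always be chosen inside the von Neumann algebra generated, \cite{Pis:SSB}, which is a close relative of the phenomenon above. Interpolation along an analytic family of representations is the method of R. Kunze and E. Stein, \cite{KuSt:UBR}. What we add is the algebras $A_r$, an isomorphism invariant which recovers $r$, and functionals which detect cohomology classes in all degrees.
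\vspace{5pt}

The paper has the following plan.

Section \ref{s:rep} collects the facts about the representations $\sigma_z$ which we need, with proofs.

Section \ref{s:ext} constructs the split extensions.

Section \ref{s:exp} introduces the invariant and computes it.

Section \ref{s:coh} constructs the cocycles and shows that they are not coboundaries. It is independent of Section \ref{s:exp}.

Section \ref{s:main} deduces the two theorems.

\section{Uniformly bounded representations}\label{s:rep}

Inner products are linear in the first variable. The bounded and the compact operators on a Hilbert space $E$ are denoted by $\sL(E)$ and $\sK(E)$. Tensor products of $C^*$-algebras are minimal. The regular representations of a discrete group are given by $\lambda_g \delta_x = \delta_{gx}$ and $\rho_g \delta_x = \delta_{xg^{-1}}$.

\subsection{The tree}
Let $G := \zz/2 * \zz/2 * \zz/2$, let $S$ be the set of its three generating involutions, and let $|\cdot|$ be the word length. The edges $\{x,xs\}$, $x \in G$, $s \in S$, make $G$ a $3$-regular tree on which $G$ acts from the left. We take the neutral element $e$ as the root.

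Define $P \in \sL(\ell^2 G)$ by $P\delta_e := 0$ and $P\delta_x := \delta_{x'}$ for $x \neq e$, where $x'$ is the parent of $x$.

\begin{lemma}\label{l:tree}
For all $n \geq 0$,
\[
\|P^n\|^2 \leq \tfrac{3}{2} \cdot 2^n \qquad \text{and} \qquad
\Big\| \sum_{|g| = n} \lambda_g \ot \rho_g \Big\| \leq \tfrac{3}{2}\,(n+1)\, 2^{n/2}.
\]
\end{lemma}
\begin{proof}
The operator $P^n (P^n)^*$ is diagonal, and its entry at $x$ counts the descendants of $x$ in generation $n$. This gives the first estimate.

The unitary $\delta_x \ot \delta_y \mapsto \delta_{yx} \ot \delta_y$ conjugates $\lambda_g \ot \rho_g$ to $1 \ot \rho_g$. The matrix of $\sum_{|g|=n}\rho_g$ is the indicator function of the pairs at distance $n$. A geodesic first moves towards the root and then away from it, so this matrix is dominated entrywise by that of $\sum_{j=0}^n (P^*)^j P^{n-j}$. The second estimate now follows from the first.
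\end{proof}

The second estimate is a special case of Haagerup's inequality, \cite{Haa:ENN}.

\subsection{The analytic family}
We use the description of the Pytlik--Szwarc representations by a cocycle on the tree, see \cite{Val:CAR}. Let $\dd$ be the open unit disc. For $z \in \dd$, let $w := \sqrt{1 - z^2}$ be the principal square root. It is holomorphic in $z$, and $0 < |w|^2 \leq 2$.

For adjacent vertices $x,y$, let $c_z(x,y) \in \sL(\ell^2 G)$ fix all basis vectors other than $\delta_x$ and $\delta_y$, and put
\[
c_z(x,y)\delta_x := w\delta_x - z\delta_y, \qquad c_z(x,y)\delta_y := w\delta_y + z\delta_x.
\]
Since $w^2 + z^2 = 1$, we have $c_z(y,x) = c_z(x,y)^{-1}$. The product
\[
c_z(x_0,x_n) := c_z(x_0,x_1)\,c_z(x_1,x_2)\cdots c_z(x_{n-1},x_n)
\]
along a path in the tree therefore depends only on its end points. Moreover, $\lambda_g c_z(x,y)\lambda_g^{-1} = c_z(gx,gy)$. Hence
\[
\sigma_z(g) := c_z(e,g)\lambda_g
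\]
is a representation of $G$ on $\ell^2 G$. It is holomorphic in $z$, it is unitary for real $z$, and $\sigma_0 = \lambda$.

\begin{lemma}\label{l:fam}
Let $z \in \dd$ and $g \in G$. Then:
\begin{enumerate}
\item $\|\sigma_z(g)\| \leq 3/(1-|z|)$.
\item $\inn{\sigma_z(g)\delta_e,\delta_e} = z^{|g|}$.
\item There is a norm continuous family of invertible operators $L_z$, $|z| < 1/\sqrt{2}$, independent of $g$, such that $\sigma_z(g) = L_z \lambda_g L_z^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e = x_0,\ldots,x_n = g$ be the geodesic, and put $v_j := c_z(e,x_j)\delta_{x_j}$. Then $v_0 = \delta_e$ and $v_j = w\delta_{x_j} + z v_{j-1}$, so that
\begin{equation}\label{eq:vj}
v_j = z^j \delta_e + w\sum_{i=1}^j z^{j-i}\delta_{x_i}.
\end{equation}
The operator $c_z(e,g)$ fixes the basis vectors off the geodesic. It sends $\delta_{x_n}$ to $v_n$, and $\delta_{x_j}$ to $w v_j - z\delta_{x_{j+1}}$ for $j < n$. Its matrix entry at $(x_i,x_j)$ is thus bounded by $2|z|^{j-i}$ for $i \leq j$ and by $1$ for $i = j+1$, and it vanishes for $i > j+1$. Summing over the diagonals gives $\|c_z(e,g)\| \leq 1 + 2/(1-|z|)$. This proves (1).

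Since $\sigma_z(g)\delta_e = v_n$, (2) follows from \eqref{eq:vj}.

Let $|z| < 1/\sqrt{2}$. Then $1 - zP$ is invertible by Lemma \ref{l:tree}. Let $D_z$ be the diagonal operator with entry $1$ at $e$ and $w$ elsewhere, and put $L_z := D_z(1 - zP)^{-1}$. By \eqref{eq:vj}, $L_z\delta_x = \sigma_z(x)\delta_e$ for all $x \in G$. Hence $L_z\lambda_g = \sigma_z(g)L_z$.
\end{proof}

\subsection{A moving eigenvalue}
Put $h_z := \sum_{s \in S}\sigma_z(s)$, and let $h_z'$ be its derivative with respect to $z$.

\begin{lemma}\label{l:eig}
Let $r \in I$. The selfadjoint operator $h_r$ has a unit eigenvector $\xi \in \ell^2 G$ with $\inn{h_r'\xi,\xi} > 0$.
\end{lemma}
\begin{proof}
For $s \in S$ we have $\sigma_r(s)\delta_e = r\delta_e + w\delta_s$ and $\sigma_r(s)\delta_s = w\delta_e - r\delta_s$, whereas $\sigma_r(s)\delta_x = \delta_{sx}$ for all other $x$. Let $f$ be a radial function, with value $f_n$ on the words of length $n$. Then $h_r f$ is radial, and
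\[
\begin{gathered}
(h_r f)_0 = 3r f_0 + 3w f_1, \qquad (h_r f)_1 = w f_0 - r f_1 + 2f_2, \\
(h_r f)_n = f_{n-1} + 2f_{n+1} \quad \text{for } n \geq 2.
\end{gathered}
\]
Take $f_0 := 3r/w$ and $f_n := (2r)^{1-n}$ for $n \geq 1$. Then $f \in \ell^2 G$ because $2r^2 > 1$, and the three formulas give $h_r f = (2r + 1/r)f$.

The only non-zero matrix entries of $h_r'$ are $3$ at $(e,e)$, $-r/w$ at $(e,s)$ and $(s,e)$, and $-1$ at $(s,s)$, where $s \in S$. Therefore
\[
\inn{h_r' f,f} = 3f_0^2 - \frac{6r}{w}f_0 - 3 = \frac{3(4r^2-1)}{1-r^2} > 0.
\]
Put $\xi := f/\|f\|$.
\end{proof}

\section{Split extensions}\label{s:ext}

Fix an integer $k \geq 1$. The case $k = 1$ will give the deformation, and general $k$ will give cohomology in degree $k+1$. Put
\[
\Gamma := G^k, \qquad B := C^*_r(\Gamma), \qquad E := \ell^2\Gamma \ot \ell^2\nn, \qquad J := B \ot \sK(E).
\]
The algebra $J$ acts non-degenerately on $\ell^2\Gamma \ot E$, and we identify $M(J)$ with its idealizer there. Thus $M(J)$ contains $b \ot x$ for all $b \in B$ and $x \in \sL(E)$, and it commutes with the unitaries
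\[
R_g := \rho_g \ot 1, \qquad g \in \Gamma.
\]

For $z = (z_1,\ldots,z_k) \in \dd^k$, define a representation of $\Gamma$ on $E$ by
\[
\beta_z(g_1,\ldots,g_k) := \sigma_{z_1}(g_1) \ot \cdots \ot \sigma_{z_k}(g_k) \ot 1.
\]

\begin{prop}\label{p:iota}
For each $z \in \dd^k$ there is a unital homomorphism $\iota_z : B \to M(J)$ with
\[
\iota_z(\lambda_g) = \lambda_g \ot \beta_z(g) \qquad \text{and} \qquad \|\iota_z\|_{\cb} \leq \prod_{i=1}^k \frac{9}{(1-|z_i|)^2}.
\]
The map $z \mapsto \iota_z$ is holomorphic in the completely bounded norm. For real $z$, $\iota_z$ is an injective $*$-homomorphism.
\end{prop}
\begin{proof}
Define an operator $W_z$ on $\ell^2\Gamma \ot E$ by $W_z(\delta_x \ot \eta) := \delta_x \ot \beta_z(x)\eta$. Its inverse is given by the same formula with $\beta_z(x^{-1})$. By Lemma \ref{l:fam}(1), both have norm at most $\prod_i 3/(1-|z_i|)$. They are locally bounded in $z$ and have holomorphic matrix entries, so they are holomorphic in operator norm. For real $z$ they are unitary.

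Put $\iota_z(b) := W_z(b \ot 1)W_z^{-1}$. The formula for $\iota_z(\lambda_g)$ follows from $\beta_z(gx)\beta_z(x)^{-1} = \beta_z(g)$. It shows that $\iota_z(\lambda_g) \in M(J)$, and hence $\iota_z(B) \subseteq M(J)$ by continuity. The other assertions follow from the properties of $W_z$.
\end{proof}

\begin{dfn}
For $r \in I$, write $\iota_r := \iota_{(r,\ldots,r)}$ and put
\[
A_r^{(k)} := J + \iota_r(B) \subseteq M(J), \qquad A_r := A_r^{(1)}.
\]
\end{dfn}

Let $\{e_m\}$ be the standard basis of $\ell^2\nn$, and let $Q_m$ be the projection of $\ell^2\Gamma \ot E$ onto $\ell^2\Gamma \ot \ell^2\Gamma \ot e_m$. Checking on elementary tensors, one sees that
\begin{equation}\label{eq:far}
\lim_{m \to \infty}\|jQ_m\| = 0 \qquad \text{for all } j \in J.
\end{equation}

\begin{lemma}\label{l:ext}
The algebra $A_r^{(k)}$ is a separable unital exact $C^*$-algebra. The formula $q(j + \iota_r(b)) := b$ defines a $*$-homomorphism $q : A_r^{(k)} \to B$ with kernel $J$. For $k = 1$, the only closed ideals of $A_r$ are $0$, $J$, and $A_r$.
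\end{lemma}
\begin{proof}
The sum of a closed ideal and a $C^*$-subalgebra of $M(J)$ is a $C^*$-algebra. Since $\iota_r(b)$ acts as the identity on the factor $\ell^2\nn$, we have $\|\iota_r(b)Q_m\| = \|b\|$ for all $m$. By \eqref{eq:far}, $J \cap \iota_r(B) = 0$, so $q$ is well-defined. The group $G$ is virtually free, so $B$ and $J$ are exact. A split extension of exact $C^*$-algebras is exact. See \cite{BrOz:CFA} for these facts.

Let $k = 1$. Then $B$ is simple by \cite{PaSa:CAF}, and hence so is $J$. A non-zero closed ideal of $A_r \subseteq M(J)$ meets $J$ non-trivially and thus contains it. Since $A_r/J \cong B$ is simple, the last claim follows.
\end{proof}

\section{The interpolation exponent}\label{s:exp}

In this section $k = 1$, so that $B = C^*_r(G)$.

\begin{dfn}\label{d:exp}
Let $J$ be a closed ideal in a $C^*$-algebra $A$. A number $\theta \in [0,1]$ is \emph{admissible} for $(A,J)$ if there is a constant $C$ with the following property. Whenever $\Pi$ is a $*$-representation of $A$ which is non-degenerate on $J$, and $b_i \in A/J$ and $c_i \in \Pi(A)'$ are finite families,
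\begin{equation}\label{eq:adm}
\inf \Big\|\sum_i \Pi(a_i)c_i\Big\| \leq C\, \Big\|\sum_i b_i \ot c_i\Big\|_{\min}^{\theta}\Big(\sum_i \|b_i\|\,\|c_i\|\Big)^{1-\theta}.
\end{equation}
Here the infimum is over all lifts $a_i \in A$ of the $b_i$.

The \emph{interpolation exponent} $\theta(A,J)$ is the supremum of the admissible numbers.
\end{dfn}

The number $0$ is always admissible. The definition involves no choices, so the exponent is invariant under $*$-isomorphisms of pairs $(A,J)$.

\begin{lemma}\label{l:lower}
For $r \in I$ we have $\theta(A_r,J) \geq -2\log_2 r$.
\end{lemma}
\begin{proof}
Let $\Pi$, $b_i$, $c_i$ be as in Definition \ref{d:exp}, and write
\[
N_0 := \Big\|\sum_i b_i \ot c_i\Big\|_{\min}, \qquad N_1 := \sum_i \|b_i\|\,\|c_i\|.
\]
Since $\Pi$ is non-degenerate on $J = B \ot \sK(E)$, we may assume that it acts on $H \ot E$ by $\Pi(b \ot x) = \pi(b) \ot x$, where $\pi$ is a unital $*$-representation of $B$ on a Hilbert space $H$. The canonical extension of $\Pi|_J$ to $M(J)$ agrees with $\Pi$ on $A_r$. It satisfies the same formula for all $x \in \sL(E)$, and we denote it by $\Pi$ as well. The operators $c_i$ commute with $\Pi(J)$, so $c_i = c_i' \ot 1$ with $c_i' \in \pi(B)'$.

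Consider the holomorphic function
\[
F : \dd \to \sL(H \ot E), \qquad F(z) := \sum_i \Pi(\iota_z(b_i))\,c_i.
\]
By Proposition \ref{p:iota},
\begin{equation}\label{eq:outer}
\|F(z)\| \leq 9(1-|z|)^{-2}N_1 \qquad \text{for all } z \in \dd.
\end{equation}

Define a unitary $U$ on $H \ot \ell^2 G \ot \ell^2\nn$ by $U(v \ot \delta_x \ot e_m) := \pi(\lambda_x)v \ot \delta_x \ot e_m$. It commutes with each $c_i$, and
\[
U(1 \ot \lambda_g \ot 1)U^* = \pi(\lambda_g) \ot \lambda_g \ot 1 = \Pi(\iota_0(\lambda_g)).
\]
Hence $F(0) = U\big(\sum_i c_i' \ot b_i \ot 1\big)U^*$, and $\|F(0)\| = N_0$.

Let $|z| < 1/\sqrt{2}$. By Lemma \ref{l:fam}(3), the operator $1 \ot L_z \ot 1$ conjugates $\Pi(\iota_0(b))$ to $\Pi(\iota_z(b))$ for $b = \lambda_g$, and thus for all $b \in B$. It also commutes with the $c_i$. Therefore
\begin{equation}\label{eq:inner}
\|F(z)\| \leq \|L_z\|\,\|L_z^{-1}\|\,N_0 \qquad \text{for } |z| < 1/\sqrt{2}.
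\end{equation}

Choose radii $0 < r_0 < 1/\sqrt{2} < r < r_1 < 1$. Apply the three circles theorem to $F$, using \eqref{eq:inner} on $|z| = r_0$ and \eqref{eq:outer} on $|z| = r_1$. This gives
\[
\|F(r)\| \leq C N_0^{\theta}N_1^{1-\theta}, \qquad \theta := \frac{\log(r_1/r)}{\log(r_1/r_0)},
\]
where $C$ depends only on $r_0$ and $r_1$. As $\iota_r(b_i)$ is a lift of $b_i$, the number $\theta$ is admissible. It tends to $-2\log_2 r$ when $r_0 \to 1/\sqrt{2}$ and $r_1 \to 1$.
\end{proof}

\begin{prop}\label{p:exp}
For $r \in I$ we have $\theta(A_r,J) = -2\log_2 r$.
\end{prop}
\begin{proof}
Let $\theta$ be admissible. Take for $\Pi$ the identity representation of $A_r$. Given $n \geq 1$, take the families $\lambda_g \in B$ and $R_g \in A_r'$, indexed by the $\frac{3}{2}\cdot 2^n$ words $g$ of length $n$.

Any lift of $\lambda_g$ has the form $a_g = \iota_r(\lambda_g) + j_g$ with $j_g \in J$. Put $v_m := \delta_e \ot \delta_e \ot e_m$. Since $\lambda_g\rho_g\delta_e = \delta_e$, Lemma \ref{l:fam}(2) and \eqref{eq:far} show that
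\[
\lim_{m \to \infty}\inn{a_g R_g v_m,v_m} = r^n.
\]
The left hand side of \eqref{eq:adm} is thus at least $\frac{3}{2}\cdot 2^n r^n$. Estimate the right hand side by Lemma \ref{l:tree} and divide by $\frac{3}{2}\cdot 2^n$ to obtain
\[
r^n \leq C\big((n+1)2^{-n/2}\big)^{\theta}.
\]
Letting $n \to \infty$, we get $r \leq 2^{-\theta/2}$, that is, $\theta \leq -2\log_2 r$. Lemma \ref{l:lower} gives the opposite inequality for the supremum.
\end{proof}

\section{Hochschild cohomology}\label{s:coh}

\subsection{Alternating sums}
Let $A$ be a unital complex algebra and let $X$ be a unital $A$-bimodule. A \emph{$k$-cochain} is a $k$-linear map $\phi : A^k \to X$. No continuity is assumed unless it is mentioned. The coboundary of $\phi$ is
\[
\begin{split}
(\partial\phi)(a_0,\ldots,a_k) := {} & a_0\phi(a_1,\ldots,a_k) + \sum_{i=1}^{k}(-1)^i\phi(a_0,\ldots,a_{i-1}a_i,\ldots,a_k) \\
& + (-1)^{k+1}\phi(a_0,\ldots,a_{k-1})a_k.
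\end{split}
\]
For a $C^*$-algebra $A$, the groups $H^n(A,A)$ are the cohomology of the subcomplex of bounded cochains. The completely bounded cohomology is defined in the same way, see \cite{SiSm:HCN}.

Put
\[
\Alt\phi(a_1,\ldots,a_k) := \sum_{\nu}\sgn(\nu)\,\phi(a_{\nu(1)},\ldots,a_{\nu(k)}),
\]
where $\nu$ runs over the permutations of $\{1,\ldots,k\}$. If $\chi$ is a $(k-1)$-cochain and $a_1,\ldots,a_k$ commute with each other, then
\begin{equation}\label{eq:alt}
\Alt(\partial\chi)(a_1,\ldots,a_k) = \sum_{i=1}^k (-1)^{i-1}\big[a_i,\Alt\chi(a_1,\ldots,\widehat{a_i},\ldots,a_k)\big].
\end{equation}
Indeed, the terms containing a product $a_i a_j$ cancel in pairs. The terms with $a_i$ on the left and on the right of $\chi$ carry the signs $(-1)^{i-1}$ and $(-1)^{k}(-1)^{k-i}$, respectively.

Let $F \subseteq A$ be a subalgebra. A cochain $\phi$ is \emph{$F$-modular} if, for all $f \in F$,
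\[
\begin{gathered}
\phi(fa_1,\ldots,a_k) = f\phi(a_1,\ldots,a_k), \qquad \phi(a_1,\ldots,a_k f) = \phi(a_1,\ldots,a_k)f, \\
\phi(\ldots,a_i f,a_{i+1},\ldots) = \phi(\ldots,a_i,fa_{i+1},\ldots).
\end{gathered}
\]
The next lemma is standard, compare \cite{Hoc:RHA}.

\begin{lemma}\label{l:findim}
Let $F \subseteq A$ be a finite dimensional semisimple subalgebra containing the unit, and let $\phi : A^k \to X$ be a cocycle, $k \geq 1$.
\begin{enumerate}
\item The cocycle $\phi$ differs from an $F$-modular cocycle by a coboundary.
\item Let $a_1,\ldots,a_k \in F$ commute with each other, and let $\omega : X \to \cc$ be linear with $\omega(a_i x) = \omega(x a_i)$ for all $i$ and $x$. Then $\omega\big(\Alt\phi(a_1,\ldots,a_k)\big) = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $F \ot F^{\mathrm{op}}$ is semisimple, so every unital $F$-bimodule $Y$ is projective. Hence $A \ot_F Y \ot_F A$ is a projective $A$-bimodule. The bar resolution of $A$ formed with tensor products over $F$ is therefore a projective resolution, and the quotient map onto it from the ordinary bar resolution is a homotopy equivalence. The bimodule maps from it to $X$ are the $F$-modular cochains. This proves (1).

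Since $F$ is a projective $F$-bimodule, the restriction of $\phi$ to $F$ is a coboundary. Thus (2) follows from \eqref{eq:alt}.
\end{proof}

\subsection{The cocycles}
For the remainder of this section we fix $k \geq 1$ and $r \in I$. We use the notation of Section \ref{s:ext}, and abbreviate
\[
A := A_r^{(k)}, \qquad \iota := \iota_r, \qquad \beta := \beta_{(r,\ldots,r)}, \qquad u_g := \iota(\lambda_g) = \lambda_g \ot \beta(g).
\]

Let $d_i : B \to M(J)$ be the partial derivative of $\iota_z$ with respect to $z_i$ at $z = (r,\ldots,r)$. By Proposition \ref{p:iota} it is completely bounded, and
\begin{equation}\label{eq:leib}
d_i(bb') = d_i(b)\iota(b') + \iota(b)d_i(b').
\end{equation}

A sequence $y \in \ell^\infty(\nn)$ acts diagonally on the factor $\ell^2\nn$ of $E$. This defines an element of $M(J)$, also denoted by $y$, which commutes with $\iota(B)$. Define
\[
\psi_y : A^k \to M(J), \qquad \psi_y(a_1,\ldots,a_k) := y\,d_1(q(a_1))\cdots d_k(q(a_k)),
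\]
and put $T_y := \partial\psi_y$.

\begin{lemma}\label{l:cocycle}
The cochain $T_y$ is a completely bounded $(k+1)$-cocycle with values in $J \subseteq A$.
\end{lemma}
\begin{proof}
It is a cocycle because $\partial^2 = 0$. In the formula for $\partial\psi_y$, replace the two outer factors $a_0$ and $a_k$ by $\iota q(a_0)$ and $\iota q(a_k)$. By \eqref{eq:leib}, the resulting sum telescopes to zero. Hence
\begin{equation}\label{eq:T}
\begin{split}
T_y(a_0,\ldots,a_k) = {} & \big(a_0 - \iota q(a_0)\big)\,\psi_y(a_1,\ldots,a_k) \\
& + (-1)^{k+1}\psi_y(a_0,\ldots,a_{k-1})\,\big(a_k - \iota q(a_k)\big).
\end{split}
\end{equation}
Both terms lie in $J$, since $a - \iota q(a) \in J$ for all $a \in A$. Each of them is a product of completely bounded linear maps applied to $a_0,\ldots,a_k$ in this order, and is thus completely bounded.
\end{proof}

\subsection{The detecting functionals}
For $t \in S$, let $t^{(i)} \in \Gamma$ have $t$ in position $i$ and $e$ elsewhere. For $s \in S^k \subseteq \Gamma$, let $s(i) \in \Gamma$ be obtained from $s$ by replacing all entries except the $i$-th one by $e$. Thus $s(1),\ldots,s(k)$ are commuting involutions with product $s$.

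Let $\xi$ be the eigenvector from Lemma \ref{l:eig}, and define the unit vectors
\[
\eta_m := \xi^{\ot k} \ot e_m \in E, \qquad \zeta_m := \delta_e \ot \eta_m \in \ell^2\Gamma \ot E.
\]
The number $\kappa_s := \inn{\beta(s)\eta_m,\eta_m}$ does not depend on $m$.

\begin{dfn}
For $m \in \nn$ and a cochain $\phi : A^k \to M(J)$, put
\[
\Lambda_m(\phi) := \sum_{s \in S^k}\big\langle \Alt\phi(u_{s(1)},\ldots,u_{s(k)})\,R_s\zeta_m,\ \zeta_m\big\rangle.
\]
\end{dfn}

\begin{lemma}\label{l:cob}
The functional $\Lambda_m$ vanishes on coboundaries.
\end{lemma}
\begin{proof}
The operator $H_i := \sum_{t \in S}u_{t^{(i)}}R_{t^{(i)}}$ is selfadjoint. Since $u_g R_g(\delta_e \ot \eta) = \delta_e \ot \beta(g)\eta$, it acts on $\zeta_m$ by applying $h_r$ to the $i$-th copy of $\xi$. So $\zeta_m$ is an eigenvector of $H_i$, and $\inn{[H_i,Z]\zeta_m,\zeta_m} = 0$ for every bounded operator $Z$.

Expand $\Lambda_m(\partial\chi)$ by \eqref{eq:alt}. In the $i$-th term, fix the entries of $s$ other than the $i$-th one, and put
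\[
Z := \Alt\chi(u_{s(1)},\ldots,\widehat{u_{s(i)}},\ldots,u_{s(k)})\prod_{j \neq i}R_{s(j)}.
\]
The operators $R_g$ commute with $M(J)$, and $R_{t^{(i)}}$ commutes with $R_{s(j)}$ for $j \neq i$. The sum over the $i$-th entry of $s$ is therefore $\pm\inn{[H_i,Z]\zeta_m,\zeta_m} = 0$.
\end{proof}

The presence of the ideal $J$ gives a stronger conclusion.

\begin{lemma}\label{l:coc}
The functional $\Lambda_m$ vanishes on all cocycles $\phi : A^k \to M(J)$.
\end{lemma}
\begin{proof}
Let $E_0 \subseteq E$ be the span of the finitely many vectors $\beta(g)\eta_m$ with $g \in (S \cup \{e\})^k$. Regard $\sL(E_0)$ as a corner of $\sK(E)$, and put $F := 1 \ot \sL(E_0) + \cc 1 \subseteq A$. By Lemma \ref{l:findim}(1) and Lemma \ref{l:cob}, we may assume that $\phi$ is $F$-modular. We show that each summand of $\Lambda_m(\phi)$ then vanishes.

Let $p \in \sK(E)$ be the projection onto $\cc\eta_m$. Fix $s \in S^k$, and let $g_1,\ldots,g_k$ be the elements $s(1),\ldots,s(k)$ in any order. Put
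\[
f_j := 1 \ot \beta(g_j\cdots g_k)p \in F \quad \text{for } 1 \leq j \leq k, \qquad f_{k+1} := 1 \ot p \in F.
\]
Then $u_{g_j}f_{j+1} = f_j\,(\lambda_{g_j} \ot p)$. Using this from right to left, together with the modularity of $\phi$, we obtain
\[
\phi(u_{g_1},\ldots,u_{g_k})\,f_{k+1} = f_1\,\phi(\lambda_{g_1} \ot p,\ldots,\lambda_{g_k} \ot p).
\]
Here $f_1 = 1 \ot \beta(s)p$ is independent of the chosen order. Moreover, $f_{k+1}R_s\zeta_m = R_s\zeta_m$ and $f_1^*\zeta_m = \overline{\kappa_s}\,\zeta_m$. The summand of $\Lambda_m(\phi)$ with index $s$ is thus equal to
\[
\kappa_s\,\omega\big(\Alt\phi(a_1,\ldots,a_k)\big), \quad \text{where } a_i := \lambda_{s(i)} \ot p \text{ and } \omega(x) := \inn{xR_s\zeta_m,\zeta_m}.
\]

The $a_i$ are commuting selfadjoint elements with $a_i^3 = a_i$, so they lie in a finite dimensional unital $C^*$-subalgebra of $A$. They satisfy $a_i\zeta_m = R_{s(i)}\zeta_m$. Consequently, for $x \in M(J)$,
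\[
\omega(a_i x) = \inn{xR_{s(i)}R_s\zeta_m,\zeta_m} = \inn{xR_sR_{s(i)}\zeta_m,\zeta_m} = \omega(xa_i).
\]
The summand vanishes by Lemma \ref{l:findim}(2).
\end{proof}

\begin{lemma}\label{l:lim}
Let $\chi : A^k \to A$ be a cochain such that $\partial\chi$ takes values in $J$. Then $\lim_{m \to \infty}\Lambda_m(\chi) = 0$.
\end{lemma}
\begin{proof}
By assumption, $\overline{\chi}(b_1,\ldots,b_k) := q\big(\chi(\iota(b_1),\ldots,\iota(b_k))\big)$ is a cocycle $B^k \to B$. For $s \in S^k$, put $x_s := \Alt\overline{\chi}(\lambda_{s(1)},\ldots,\lambda_{s(k)})$. Then
\[
\Alt\chi(u_{s(1)},\ldots,u_{s(k)}) - \iota(x_s) \in J.
\]
Since $R_s\zeta_m$ lies in the range of $Q_m$, \eqref{eq:far} reduces the claim to $\inn{\iota(x_s)R_s\zeta_m,\zeta_m} = 0$.

Let $\tau$ be the canonical trace on $B$. Evaluating on the elements $\lambda_g$ shows that
\[
\inn{\iota(b)R_s\zeta_m,\zeta_m} = \kappa_s\,\tau(b\lambda_s) \qquad \text{for all } b \in B.
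\]
The commuting involutions $\lambda_{s(i)}$ generate a finite dimensional $C^*$-algebra and commute with $\lambda_s$. Lemma \ref{l:findim}(2) therefore applies to $\overline{\chi}$ and the functional $b \mapsto \tau(b\lambda_s)$. It yields $\tau(x_s\lambda_s) = 0$.
\end{proof}

\begin{prop}\label{p:nontriv}
Let $y \in \ell^\infty(\nn)$. If $T_y = \partial\chi$ for some cochain $\chi : A^k \to A$, bounded or not, then $y \in c_0(\nn)$.
\end{prop}
\begin{proof}
We first compute $\Lambda_m(\psi_y)$. Let $s = (s_1,\ldots,s_k) \in S^k$. The operator $\iota_z(\lambda_{s(j)})$ depends only on $z_j$, so $d_i(\lambda_{s(j)}) = 0$ for $i \neq j$. Only the identity permutation contributes to the alternating sum, and
\[
\Alt\psi_y(u_{s(1)},\ldots,u_{s(k)}) = \lambda_s \ot \sigma_r'(s_1) \ot \cdots \ot \sigma_r'(s_k) \ot y.
\]
Summing over $s$ gives
\[
\Lambda_m(\psi_y) = y_m\,\inn{h_r'\xi,\xi}^k.
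\]

The difference $\psi_y - \chi$ is a cocycle with values in $M(J)$. By Lemma \ref{l:coc}, $\Lambda_m(\psi_y) = \Lambda_m(\chi)$ for all $m$. This tends to zero by Lemma \ref{l:cocycle} and Lemma \ref{l:lim}. Since $\inn{h_r'\xi,\xi} \neq 0$ by Lemma \ref{l:eig}, it follows that $y_m \to 0$.
\end{proof}

\section{The main theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:coh}]
Fix $r \in I$, and let $A$ be the unitization of the $c_0$-direct sum $\bigoplus_{k \geq 1}A_r^{(k)}$. It is separable and exact by Lemma \ref{l:ext}.

Let $n \geq 2$ and $k := n-1$. The unit $p$ of $A_r^{(k)}$ is a central projection in $A$ with $pA = A_r^{(k)}$. For $y \in \ell^\infty(\nn)$, Lemma \ref{l:cocycle} shows that
\[
\widetilde{T}_y(a_1,\ldots,a_n) := T_y(pa_1,\ldots,pa_n)
\]
is a completely bounded $n$-cocycle on $A$ with values in $A$. If $\widetilde{T}_y = \partial\chi$, then the restriction of $p\chi$ to $pA$ is a primitive of $T_y$ with values in $pA$. By Proposition \ref{p:nontriv}, this forces $y \in c_0(\nn)$.

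The kernel of the linear map $y \mapsto [\widetilde{T}_y]$ is thus contained in $c_0(\nn)$, both for bounded and for completely bounded cohomology. Since $\ell^\infty(\nn)/c_0(\nn)$ has dimension $2^{\aleph_0}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:def}]
Take $k = 1$. The algebras $A_r$ act on the separable Hilbert space $\ell^2 G \ot E$. By Lemma \ref{l:ext}, they are separable, unital, and exact, and $J$ is their only non-trivial closed ideal.

(1) Two $C^*$-algebras which are isomorphic as complex algebras are $*$-isomorphic, by a theorem of Gardner, \cite{Gar:ICA}. A $*$-isomorphism $A_r \to A_t$ must map $J$ onto $J$. Hence $\theta(A_r,J) = \theta(A_t,J)$, and $r = t$ by Proposition \ref{p:exp}.

(2) Put $\Theta_{t,r}(j + \iota_r(b)) := j + \iota_t(b)$. This is a unital $*$-preserving linear map with inverse $\Theta_{r,t}$. Since $\Theta_{t,r} - \id = (\iota_t - \iota_r) \circ q$, we have
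\[
\|\Theta_{t,r} - \id\|_{\cb} \leq \|\iota_t - \iota_r\|_{\cb}.
\]
For $x \in I$, Proposition \ref{p:iota} gives $\|\iota_z\|_{\cb} \leq 36(1-x)^{-2}$ on the circle $|z - x| = (1-x)/2$. By Cauchy's estimate, the derivative of $\iota_z$ at $x$ has completely bounded norm at most $72(1-x)^{-3}$. Integration between $r$ and $t$ proves (2). Applying (2) to both $\Theta_{t,r}$ and $\Theta_{r,t}$ shows that the Hausdorff distance between the unit balls of $A_r$ and $A_t$ is at most twice the stated bound.

(3) For $a = j + \iota_r(b)$ and $a' = j' + \iota_r(b')$ we have
\[
m_t(a,a') = jj' + j\,\iota_t(b') + \iota_t(b)\,j' + \iota_r(bb').
\]
The maps $a \mapsto j$ and $a \mapsto b$ are bounded, so $t \mapsto m_t$ is real analytic in norm by Proposition \ref{p:iota}. Its derivative at $t = r$ is
\[
(a,a') \mapsto j\,d_1(b') + d_1(b)\,j'.
\]
By \eqref{eq:T}, this is the cocycle $T_y$ for the constant sequence $y = 1$. It is not a coboundary, by Proposition \ref{p:nontriv}.
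\end{proof}

\begin{thebibliography}{CSSWW12}

\bibitem[BrOz08]{BrOz:CFA}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88, American Mathematical Society, 2008.

\bibitem[BOT13]{BOT:US}
M.~Burger, N.~Ozawa, and A.~Thom, \emph{On Ulam stability}, Israel J. Math. \textbf{193} (2013), 109--129.

\bibitem[ChCh83]{ChCh:COI}
M.-D. Choi and E.~Christensen, \emph{Completely order isomorphic and close $C^*$-algebras need not be $*$-isomorphic}, Bull. London Math. Soc. \textbf{15} (1983), 604--610.

\bibitem[CSSWW12]{CSSWW:PNC}
E.~Christensen, A.~M. Sinclair, R.~R. Smith, S.~A. White, and W.~Winter, \emph{Perturbations of nuclear $C^*$-algebras}, Acta Math. \textbf{208} (2012), 93--150.

\bibitem[Gar65]{Gar:ICA}
L.~T. Gardner, \emph{On isomorphisms of $C^*$-algebras}, Amer. J. Math. \textbf{87} (1965), 384--396.

\bibitem[Haa79]{Haa:ENN}
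U.~Haagerup, \emph{An example of a nonnuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem[Hoc56]{Hoc:RHA}
G.~Hochschild, \emph{Relative homological algebra}, Trans. Amer. Math. Soc. \textbf{82} (1956), 246--269.

\bibitem[Joh77]{Joh:PBA}
B.~E. Johnson, \emph{Perturbations of Banach algebras}, Proc. London Math. Soc. (3) \textbf{34} (1977), 439--458.

\bibitem[Joh82]{Joh:CPT}
B.~E. Johnson, \emph{A counterexample in the perturbation theory of $C^*$-algebras}, Canad. Math. Bull. \textbf{25} (1982), 311--316.

\bibitem[KaKa72]{KaKa:PNA}
R.~V. Kadison and D.~Kastler, \emph{Perturbations of von Neumann algebras. I. Stability of type}, Amer. J. Math. \textbf{94} (1972), 38--54.

\bibitem[KaRi71]{KaRi:COA}
R.~V. Kadison and J.~R. Ringrose, \emph{Cohomology of operator algebras. I. Type I von Neumann algebras}, Acta Math. \textbf{126} (1971), 227--243.

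\bibitem[KuSt60]{KuSt:UBR}
R.~A. Kunze and E.~M. Stein, \emph{Uniformly bounded representations and harmonic analysis of the $2 \times 2$ real unimodular group}, Amer. J. Math. \textbf{82} (1960), 1--62.

\bibitem[Ope26]{Ope:VHB}
OpenAI, \emph{Vanishing of higher bounded Hochschild cohomology}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[PaSa79]{PaSa:CAF}
W.~L. Paschke and N.~Salinas, \emph{$C^*$-algebras associated with free products of groups}, Pacific J. Math. \textbf{82} (1979), 211--221.

\bibitem[Pis07]{Pis:SSB}
G.~Pisier, \emph{Simultaneous similarity, bounded generation and determinacy}, Tohoku Math. J. (2) \textbf{59} (2007), 79--99.

\bibitem[PySz86]{PySz:AFU}
T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem[RaTa77]{RaTa:HCP}
I.~Raeburn and J.~L. Taylor, \emph{Hochschild cohomology and perturbations of Banach algebras}, J. Funct. Anal. \textbf{25} (1977), 258--266.

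\bibitem[SiSm95]{SiSm:HCN}
A.~M. Sinclair and R.~R. Smith, \emph{Hochschild cohomology of von Neumann algebras}, London Mathematical Society Lecture Note Series, vol.~203, Cambridge University Press, 1995.

\bibitem[Val90]{Val:CAR}
A.~Valette, \emph{Cocycles d'arbres et repr\'esentations uniform\'ement born\'ees}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{310} (1990), 703--708.

\end{thebibliography}

\end{document}
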